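\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\CC}{\mathcal C^{\underline\nu}}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sB}{\mathsf B}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
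\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Conjugacy classes of smooth one-dimensional maps]{Conjugacy classes of smooth one-dimensional maps are smooth contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan conjectured that the conjugacy class of an analytic (resp.\ smooth) interval map with hyperbolic periodic orbits is a connected analytic (resp.\ smooth) manifold. The analytic case is a theorem of Clark and van Strien. Building on it, we prove the smooth case. Among $C^\infty$ maps with critical points of prescribed finite orders, every such class is an embedded $C^\infty$ submanifold of finite codimension, and it is contractible. Among $C^r$ maps it is a contractible $C^k$ Banach submanifold, once $r$ exceeds a bound which depends only on $k$ and on the critical orders. The new ingredient is a polynomial bound for the mean time which complex orbits spend at a given distance from the real line.
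\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

Sullivan's method of quasiconformal deformation turns an invariant Beltrami coefficient into a family of mutually conjugate maps. For interval maps whose periodic orbits are hyperbolic, Sullivan conjectured that topological conjugacy classes are connected manifolds, both in the analytic and in the smooth category, see \cite[\S1]{CvS1}. The analytic case was settled by Clark and van Strien \cite{CvS2}, who show that conjugate analytic maps are quasiconformally conjugate on a complex neighbourhood of the interval.

For smooth maps this approach meets an obstruction, which is pointed out in \cite{CvS1,CdFvS}. A smooth map has only asymptotically holomorphic extensions, and the iterates of such an extension have in general unbounded dilatation. In this paper we get around this by using Beltrami coefficients which are invariant only up to an error that vanishes to high order on the real line. This allows us to prove the smooth case of the conjecture.

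Let $I=[-1,1]$. Fix $\underline\nu=(\ell_1,\dots,\ell_\nu)$ with integers $\ell_i\ge2$, and put $\ell=\max\ell_i$. For $\ell+3\le r\le\infty$, let $\CC_r$ be the space of $C^r$ maps $f\colon I\to\R$ such that
\begin{itemize}
\item $f(\partial I)\subset\partial I$, and the periodic points in $\partial I$ are hyperbolic repelling;
\item $f$ has exactly $\nu$ critical points $-1<c_1<\dots<c_\nu<1$, and the first non-vanishing derivative of $f$ at $c_i$ has order $\ell_i$.
\end{itemize}
This is a $C^{r-\ell}$ submanifold of finite codimension of $C^r(I)$. We leave the condition $f(I)\subset I$ out of the definition so that the ambient space has no boundary.

A periodic point is \emph{hyperbolic} if its multiplier is not $\pm1$. Suppose that $f\in\CC_r$ maps $I$ into $I$ and has only hyperbolic periodic points. Its \emph{conjugacy class} $\TT^r_f$ consists of all $g\in\CC_r$ with the same two properties which are conjugate to $f$ by an increasing homeomorphism of $I$ that matches the critical points. As in \cite{CvS2}, $\zeta(f)$ denotes the largest number of critical points in basins of attracting cycles whose orbits are infinite and pairwise disjoint.

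\begin{thmx}[Manifold structure]\label{thmA}
There are integers $r_1\le r_2\le\cdots$, depending only on $\underline\nu$, with the following property. Let $f\colon I\to I$ in $\CC_r$ have only hyperbolic periodic points.
\begin{enumerate}
\item If $r_k\le r<\infty$, then $\TT_f^r$ is an embedded $C^k$ Banach submanifold of $\CC_r$ of codimension $\nu-\zeta(f)$.
\item If $r=\infty$, then $\TT_f^\infty$ is an embedded $C^\infty$ Fr\'echet submanifold of $\CC_\infty$ of codimension $\nu-\zeta(f)$.
\end{enumerate}
\end{thmx}

Statement (2) holds in a strong sense. The class is locally the zero set of a submersion to $\R^{\nu-\zeta(f)}$ which, for each $k$ and near each point, is $C^k$ with respect to some $C^r$ norm.

\begin{thmx}[Conjugacy classes are contractible]\label{thmB}
Let $f$ be as in Theorem~\ref{thmA}, with $r_1\le r\le\infty$. Then $\TT^r_f$ is contractible, and in particular path connected. Moreover, polynomials are dense in $\TT_f^r$.
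\end{thmx}

Nothing is assumed about the combinatorics of $f$. It may be infinitely renormalizable of any type, and may have critical points of odd order and attracting or superattracting cycles. The numbers $r_k$ given by the proof are large, and we do not reach $C^3$ maps.

For analytic maps the manifold structure is due to Avila, Lyubich and de Melo \cite{ALM} and Clark \cite{C} in the unimodal case, and to \cite{CvS2} in general. Hybrid classes of holomorphic maps are treated by Lyubich \cite{Ly} and by Lin, Shen and Wang \cite{LSW}. For smooth maps with a non-periodic recurrent critical point, the results known to us rest on hyperbolicity of renormalization. De Faria, de Melo and Pinto \cite{dFdMP} obtain $C^1$ manifolds for $C^4$ infinitely renormalizable unimodal maps of bounded type, and Clark and Trejo \cite{CT} treat certain multimodal maps on the boundary of chaos. For piecewise expanding maps, see \cite{BS,GSm}.

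\subsection{Results that we use}
Let $\Omega_a=\{z\in\C:\dist(z,I)<a\}$. Let $\mathcal A_a^{\underline\nu}$ be the space of maps in $\CC_\infty$ which extend holomorphically to $\Omega_a$, with no further critical points, and continuously to $\overline{\Omega_a}$. It carries the supremum metric. We rely on the following result from the preprint \cite{CvS2}. It is used only in Sections~\ref{sec:graph} and~\ref{sec:contr}.

\begin{thm}[{\cite[Theorems A(2) and B(2)]{CvS2}}]\label{thm:CvS}
Suppose that $f\colon I\to I$ lies in $\mathcal A_a^{\underline\nu}$ and has no periodic point with multiplier $0$ or $\pm1$. Then $\TT_f^\infty\cap\mathcal A_a^{\underline\nu}$ is a contractible embedded real analytic Banach submanifold of $\mathcal A_a^{\underline\nu}$ of codimension $\nu-\zeta(f)$.
\end{thm}

We also need three facts about a map $f\colon I\to I$ in $\CC_{\ell+3}$ with only hyperbolic periodic points. Let $J(f)$ be the complement in $I$ of the basins of the attracting cycles, and let $S$ denote the Schwarzian derivative.
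\begin{enumerate}
\item[(F1)] The map $f$ has no wandering intervals and only finitely many attracting cycles, see \cite[Chapter IV]{dMvS} and \cite{vSV}.
\item[(F2)] The points of $J(f)$ whose orbits avoid a given neighbourhood of the critical points in $J(f)$ form a uniformly expanding set (Ma\~n\'e), see \cite[\S III.5]{dMvS}.
\item[(F3)] Each critical point in $J(f)$ has a neighbourhood $U$ such that $Sf^{n+1}(x)<0$ whenever $f^n(x)\in U$, $n\ge0$ and $Df^{n+1}(x)\neq0$, see \cite{vSV}. The unimodal case is in \cite{Koz}.
\end{enumerate}

\subsection{Notation and terminology}
We write $z=x+iy$, and $D(z,t)$ is a Euclidean disc. A function on $\C$ is \emph{symmetric} if it commutes with complex conjugation. The $C^r$ norm is $\|\cdot\|_r$. The letter $C$ denotes constants which may change from line to line. They may depend on $f$ and on the exponent $M$ below, but not on the map $g$ near $f$.

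\section{Organisation of the paper and the main ideas}

Part A is about the linearised conjugacy equation $v=\alpha\circ g-Dg\cdot\alpha$, for all $g$ near $f$. We extend $g$ to an asymptotically holomorphic map $G$. It expands a metric comparable to $|dz|/|y|$, and its distortion is controlled by its expansion. An inequality in the manner of Lasota and Yorke \cite{LY} then shows that $\sum_k|\im G^k(z)|^N$ is bounded on average, where $N$ depends only on $\ell$.

Next we damp the pullback of Beltrami differentials at a rate $|y|^M$, with $M$ much larger than $N$. The damping makes the pullback series bounded. By the previous estimate, the error which it causes is an operator with compact square. An index count, combined with a variant of Sullivan's argument against wandering domains \cite{Su}, gives Theorem~\ref{thm:key}. This is our substitute for the Key Estimate of \cite{ALM}.

In Part B we integrate these vector fields. This shows that the class of $f$ contains analytic maps, and that any two of its points near $f$ flow to the same sheet of the analytic class. Hence the class is locally a Lipschitz graph. An induction improves the regularity of the graph. Finally, we deform compact families in the class into families of polynomials, where Theorem~\ref{thm:CvS} contracts them.

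\part*{Part A: Almost invariant Beltrami differentials}

\section{The Schwarzian derivative is negative up to a coboundary}

Fix $f\colon I\to I$ in $\CC_r$ with only hyperbolic periodic points. Let $\Cr$ be its critical set, $\Cr_0=\Cr\cap J(f)$ and $d=\#\Cr_0$. Put
\[
X^r=\{v\in C^r(I):\ v(\pm1)=0,\ D^jv(c_i)=0\text{ for }1\le j<\ell_i\}.
\]
The maps $g\in f+X^r$ near $f$ lie in $\CC_r$ and have critical set $\Cr$. Until the proof of Theorem~\ref{thmA} we only consider such maps. Polynomials are dense in $X^r$ and in $f+X^r$. We extend functions from $I$ to $\R$ by a fixed linear operator which is bounded in every $C^r$ norm \cite{Se}.

Choose compact neighbourhoods $Y\Subset Y^+\subset(-2,2)$ of $J(f)$ in $\R$, each a finite union of intervals. We require that $Y^+$ contains no attracting periodic point and no critical point outside $\Cr_0$. We also require that, for $g$ near $f$, every point of $Y^+\setminus I$ eventually leaves $Y^+$. This is possible since $\partial I$ is repelling. Define
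\[
J(g)=\{x: g^n(x)\in Y^+\text{ for all }n\ge0\}\subset I .
\]
For $g=f$ this agrees with the earlier definition. By compactness, $J(g)$ lies in any given neighbourhood of $J(f)$ when $g$ is close enough to $f$. Let $\Pi$ be the union of $\Cr$ and the attracting cycles of $f$.

\begin{lem}\label{lem:sep}
Every non-empty open interval with both endpoints in $J(f)$ has an iterate which meets $\Pi$.
\end{lem}

\begin{proof}
Otherwise all iterates of $f$ are monotone on the interval. By (F1), some image of it lies in a closed interval which an iterate $f^p$ maps increasingly into itself. The endpoints then land on two repelling fixed points of $f^p$. Between these lies an attracting one, a contradiction.
\end{proof}

Let $\tau(x)=\min(1,\dist(x,\Cr))$. For unimodal maps, a version of the next proposition is due to Graczyk, Sands and \'Swi\c{a}tek \cite{GSS}.

\begin{prop}\label{prop:schw}
There is $q\in C^\infty_c(\R)$ such that, for $g$ close to $f$ in $C^{\ell+3}$,
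\[
s_g:=-\tfrac13\big(Sg+(Dg)^2\,q\circ g-q\big)\ \ge\ \tau^{-2}/C\qquad\text{on }Y^+\setminus\Cr .
\]
\end{prop}

\begin{proof}
The function $\tau^2Sg$ is jointly continuous in $(g,x)$ and equals $(1-\ell_i^2)/2$ at $c_i$. So it suffices to find $q$ and $j$ with $\max(Sf,-j)+(Df)^2q\circ f-q<0$ on $Y^+$.

Suppose there are none. By Hahn--Banach, for each $j$ there is a probability measure $\sigma_j$ on $Y^+$ with $f_*((Df)^2\sigma_j)=\sigma_j$ and $\int\max(Sf,-j)\,d\sigma_j\ge0$. A weak limit $\sigma$ satisfies
\begin{equation}\label{eq:sigma}
f_*\big((Df)^2\sigma\big)=\sigma,\qquad \int Sf\,d\sigma\ge0 .
\end{equation}
Since $Sf$ is bounded above, it is integrable, and $\sigma(\Cr)=0$. Preimages of null sets are therefore null. Thus almost every point lies in $J(f)$ and never hits $\Cr$. Let $U$ be the union of the neighbourhoods in (F3). As $\int(Df^n)^2d\sigma=1$ for all $n$, (F2) shows that the first entry time $t(x)\ge0$ to $U$ is finite almost everywhere. In particular $\sigma(U)>0$.

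Let $Q_n(x)=Sf^{t(x)+1}(x)<0$ if $t(x)\le n$, and $Q_n(x)=0$ otherwise. The chain rule gives
\[
Q_{n+1}=1_{\{t\le n+1\}}Sf+1_{\R\setminus U}(Df)^2Q_n\circ f .
\]
By induction each $Q_n$ is integrable. Integrating, and using \eqref{eq:sigma} and $Q_{n+1}\le Q_n$, we get
\[
\int_{\{t\le n+1\}}Sf\,d\sigma\le\int_U(Df)^2\,Q_n\circ f\,d\sigma .
\]
The right hand side decreases to a limit in $[-\infty,0)$. This contradicts \eqref{eq:sigma}.
\end{proof}

\section{The complex extension expands a metric of hyperbolic type}

Let $M\ge4$ be an even integer, and put $n=M+3\ell+2$ and $r(M)=n+8$. In the rest of Part A, $f$ is $C^{r(M)}$ and $g$ is close to $f$ in $C^{r(M)}$. Define
\[
G(x+iy)=\sum_{k=0}^n\frac{D^kg(x)}{k!}(iy)^k,\qquad\text{so that}\qquad \db G=\frac{D^{n+1}g(x)}{2\,n!}(iy)^n .
\]
The extension of $f$ is called $F$. Put $\mu_G=\db G/\partial G$ and $G^*\mu=(\mu\circ G)\,\overline{\partial G}/\partial G$.

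We use the metric $\rho|dz|$, where $\rho=e^{-q(x)y^2/3}/|y|$. We only do so close enough to $\R$ that $\frac12\le\rho|y|\le2$. The symbol $|\nabla\cdot|$ refers to this metric. Where $z$ and $G(z)$ are not real, the least expansion and the Jacobian of $G$ in this metric are
\[
\lambda=e^\Lambda(1-|\mu_G|),\qquad \Jac=e^{2\Lambda}(1-|\mu_G|^2),\qquad\text{where } e^\Lambda=|\partial G|\,\rho\circ G/\rho .
\]
Let $\theta=|y|/\tau(x)$. For deep renormalizations of bounded type, expansion of the hyperbolic metric was proved in \cite{CdFvS}.

\begin{lem}\label{lem:geom}
There are $L\ge1$, depending only on $\ell$, and $y_1>0$ such that the following holds on $\Sigma=\{x\in Y^+,\ |y|\le2y_1\}$.
\begin{enumerate}
\item $G$ has bounded valence, $|\mu_G|\le\frac1{10}$, $|\partial G|\ge|y|^{\ell-1}/C$ and $|\im G|\le C|y||\partial G|$. On each disc $D(z,|y|/C)$ it is a diffeomorphism with bounded distortion.
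\item $1-1/\lambda\ge\min(\theta,1)^2/C\ge y^2/C$, and $|\nabla\log\Jac|\le L(\lambda-1)$.
\item If $0<\theta\le1/C$, then $G(z)\notin\R$, and $DG(z)$ distorts the hyperbolic metric by a factor at most $1+C\theta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The passage from $g$ to $G$ commutes with real affine changes of coordinates. For $x\in Y^+\setminus\Cr$, the maps $t\mapsto(g(x+\tau t)-g(x))/(\tau Dg(x))$ are bounded in $C^{r(M)}$ on a fixed neighbourhood of $0$. The function
\[
\Lambda=\log\frac{|y||\partial G|}{|\im G|}-\tfrac13\big(q(\re G)(\im G)^2-q(x)y^2\big)
\]
is even in $y$, and in these rescaled coordinates it is bounded in $C^5$. Taylor's formula and Proposition~\ref{prop:schw} give, for small $\theta$,
\[
\Lambda=s_g(x)y^2(1+O(\theta)),\qquad|\nabla\Lambda|=2s_g(x)y^2(1+O(\theta)),\qquad s_g(x)y^2\asymp\theta^2 .
\]
Also $|\mu_G|+|\nabla\mu_G|=O(\theta^3)$. So there is $\epsilon>0$ such that all assertions hold where $\theta\le\epsilon$, with $L=5$.

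If $\theta\ge\epsilon$, then $z$ is within $O(y_1/\epsilon)$ of a critical point $c_i$. Rescaled about $c_i$ at the scale $|z-c_i|$, the map $G$ tends to $w\mapsto w^{\ell_i}$ in $C^2$ as $y_1\to0$, uniformly in $g$. The quantities $1/\lambda$ and $|\nabla\log\Jac|/\lambda$ do not have $\im G$ in a denominator. So they converge uniformly to their values for $w^{\ell_i}$ and the hyperbolic metric. For this model, with $\varphi=\arg w\in(0,\pi)$,
\[
\frac1\lambda=\frac{|\sin\ell_i\varphi|}{\ell_i\sin\varphi}<1,\qquad \frac{|\nabla\log\Jac|}{\lambda}\le4 ,
\]
and $|\nabla\log\Jac|/(\lambda-1)\to4$ as $\varphi\to0,\pi$. Hence this last ratio is bounded on $(0,\pi)$ in terms of $\ell_i$ alone. The lemma follows for $y_1$ small.
\end{proof}

\section{Orbits spend a polynomial time at each height}

Choose a smooth symmetric function $\chi_1\colon\C\to[0,1]$ supported in the interior of $\Sigma$. We require that for $|y|\le y_1$ it depends only on $x$, and equals $1$ for $x$ near $Y$. For small $y_0\in(0,y_1)$, to be fixed in Section~\ref{sec:hor}, put
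\[
\chi_2=\big(1-(y/y_0)^M\big)_+,\quad\chi=\chi_1\chi_2,\quad Z=\supp(D\chi_1)\cap\{|y|\le y_0\},\quad\omega=1-\chi_2+1_Z .
\]
Define, on Beltrami differentials $\eta$ and on functions $\varphi\ge0$,
\[
\GG\eta=\sum_{k\ge0}(\chi G^*)^k\eta,\qquad\GG^+\varphi=\sum_{k\ge0}\Big(\prod_{j<k}\chi\circ G^j\Big)\varphi\circ G^k .
\]
Then $|\GG\eta|\le\GG^+|\eta|$ and $(1-\chi G^*)\GG\eta=\eta$. By telescoping, $\GG^+(1-\chi)\le1$. The compact set $Z\cap\R$ is disjoint from $J(f)$, so an orbit starting in $Z$ leaves $\supp\chi$ within a bounded time. Hence
\begin{equation}\label{eq:Gomega}
\GG^+\omega\le C,\qquad\text{with $C$ independent of $y_0$.}
\end{equation}
This bounds $\GG^+$ on weights of size $|y|^M$. The next proposition shows that on average one can take an exponent which does not depend on $M$. Let $\Delta=D(0,4)\Supset\Sigma$ and $N=16L+2$.

\begin{prop}\label{prop:green}
For $x\in\R$ and $t>0$, we have $\displaystyle\int_{D(x,t)}\GG^+(|y|^N1_\Delta)\,dA\le Ct^2$.
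\end{prop}

\begin{proof}
By a Whitney covering it suffices to bound the mean over each disc $D(z,|y|/4)$. We may assume $|y|\le2y_0$, since otherwise $\chi=0$ on this disc. In this proof, integrals are taken with respect to $\rho^2dA$.

Take a Lipschitz function $h_0\ge0$, supported in $D(z,|y|/2)$ and equal to $1$ on $D(z,|y|/4)$, with $\int(h_0+|\nabla h_0|)\le C$. On $\C\setminus\R$ define the locally Lipschitz functions
\[
h_{k+1}(w)=\sum_{G(w')=w}\frac{\chi h_k}{\Jac}(w').
\]
Then $\sum_k\int h_k\varphi=\int h_0\,\GG^+\varphi$. Let $p_k=(|\nabla h_k|-Lh_k)_+$. By Lemma~\ref{lem:geom}(2),
\[
|\nabla h_{k+1}|\le\sum\frac{\chi(Lh_k+p_k)+L(\lambda-1)\chi h_k+|\nabla\chi|h_k}{\lambda\Jac}
= Lh_{k+1}+\sum\frac{\chi p_k+|\nabla\chi|h_k}{\lambda\Jac}.
\]
Therefore $\int p_{k+1}\le\int\chi p_k/\lambda+\int|\nabla\chi|h_k$. We sum over $k$. Since $|\nabla\chi|\le C\omega$ and $1-\chi/\lambda\ge y^2/C$, estimate \eqref{eq:Gomega} gives
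\begin{equation}\label{eq:pk}
\sum_k\int y^2p_k\le C\int p_0+C\int h_0\,\GG^+\omega\le C .
\end{equation}
Now $h_k(x+iy)\le\int_y^\infty|\partial_yh_k|\,dy$ for $y>0$, and similarly for $y<0$. Fubini's theorem and $\frac12\le\rho|y|\le2$ yield
\[
\int h_k|y|^N\le\frac8{N-1}\int|\nabla h_k||y|^N\le\frac1{2L}\int(Lh_k+p_k)|y|^N .
\]
So $\int h_k|y|^N\le\int p_k|y|^N\le\int y^2p_k$, and \eqref{eq:pk} completes the proof.
\end{proof}

We call an even integer $M$ \emph{admissible} if $M>4\max(N,\ell+2)$, and assume this from now on. We shall use the norm
\[
\|\eta\|_*=\sup_{x\in\R,\,t>0}\Big(t^{-2}\int_{D(x,t)}|\eta|^3dA\Big)^{1/3}.
\]

\begin{cor}\label{cor:green}
If $|\eta|\le|y|^{3M/4}1_\Delta$, then $\|\GG\eta\|_*\le C$.
\end{cor}

\begin{proof}
Let $u_j=\GG^+1_{\Delta\cap\{2^{-j-1}<|y|\le2^{-j}\}}$. By \eqref{eq:Gomega}, $u_j\le C2^{jM}$. By the proposition, the means of $u_j$ over the discs $D(x,t)$ are at most $C2^{jN}$. So $\|u_j\|_*\le C2^{j(2M+N)/3}$. Since $(2M+N)/3<3M/4$, the series $\sum2^{-3jM/4}\|u_j\|_*$ converges.
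\end{proof}

\section{A damped pullback operator}

We need to modify a vector field without changing it on $\R$. For this we use reproducing kernels of Ahlfors--Bers type. Let $m=M+3$. For symmetric $\eta$ and $y>0$, put
\[
\sP\eta(z)=\frac1\pi\int_{\im w>0}\frac{\eta(w)}{z-w}\Big(\frac{z-\bar z}{w-\bar z}\Big)^mdA,\qquad
\sB\eta(z)=-\frac m\pi\int_{\im w>0}\frac{(z-\bar z)^{m-1}}{(w-\bar z)^{m+1}}\,\eta(w)\,dA .
\]
Extend both functions by symmetry, and by $0$ on $\R$.

\begin{lem}\label{lem:PB}
If $0\le s\le M+1$ and $\||y|^{-s}\eta\|_*\le1$, then $\sP\eta$ is continuous, and
\[
|\sP\eta|\le C|y|^{s+1},\qquad|\sB\eta|\le C|y|^s,\qquad\db\sP\eta=\eta-\sB\eta .
\]
If $\alpha$ is symmetric, bounded and continuous, vanishes on $\R$, and $\|\db\alpha\|_*<\infty$, then $\sP\db\alpha=\alpha$ and $\sB\db\alpha=0$.
\end{lem}

\begin{proof}
Apply H\"older's inequality on $D(x,2y)$ and on the dyadic annuli about it. The $j$-th annulus contributes $2^{j(s+1-m)}$ times the stated bounds. The formula for $\db\sP\eta$ follows from $\partial_{\bar z}\frac{z-\bar z}{w-\bar z}=\frac{z-w}{(w-\bar z)^2}$. The last assertion is the Cauchy--Pompeiu formula for $\alpha(w)(w-\bar z)^{-m}$ on the upper half-plane.
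\end{proof}

Let $\mu$ be symmetric and supported in $\Delta$, with $\|\mu\|_*<\infty$. Let $\alpha=T\mu$ be its Cauchy transform, so that $\db\alpha=\mu$ and $\alpha(\infty)=0$. The standard estimates \cite[Chapter 4]{AIM} give $\|\alpha\|_\infty+\|\partial\alpha\|_{L^3}\le C\|\mu\|_*$. Summing over dyadic annuli gives
\begin{equation}\label{eq:loglip}
|\alpha(w)-\alpha(x)|\le C\|\mu\|_*\,|w-x|\log(2+1/|w-x|)\qquad(x\in\R,\ w\in\C).
\end{equation}
Choose polynomials $w_c\in X^r$ with $w_c(c')=\delta_{cc'}$ for $c,c'\in\Cr_0$. Define the \emph{pullback} of $\alpha$ by
\[
\tilde\alpha=\chi_1\frac{u}{\partial G},\qquad u=\alpha\circ G-\sum_{c\in\Cr_0}\alpha(g(c))\,w_c .
\]
By \eqref{eq:loglip} it is continuous and vanishes on $\Cr$. We have
\[
b:=\db\tilde\alpha=\chi_1G^*\mu+\kappa+e,\qquad\kappa=\frac{u\,\db\chi_1}{\partial G},\qquad e=\chi_1\Big(\mu_G\,\partial\alpha\circ G-\frac{u\,\db\partial G}{(\partial G)^2}\Big).
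\]
Lemma~\ref{lem:geom}(1) gives $\|\chi_1G^*\mu\|_*\le C\|\mu\|_*$. Together with the choice of $n$ and a change of variables, it also gives $\||y|^{-M-2}e\|_{L^3}\le C\|\mu\|_*$. Hence
\begin{equation}\label{eq:be}
\|b\|_*+\|\kappa\|_\infty+\||y|^{-M-1}e\|_*\le C\|\mu\|_* .
\end{equation}
Fix a smooth symmetric cut-off function $\psi$, supported in $\Delta$ and equal to $1$ on $\Sigma$. The \emph{damped pullback} of $\alpha$ is
\[
\hat\alpha=\tilde\alpha-\psi\beta,\qquad\beta=(1-\chi_2)\sP b+\chi_2\sP e .
\]
It equals $\tilde\alpha$ on $\R$. By Lemma~\ref{lem:PB},
\begin{equation}\label{eq:K}
\begin{gathered}
\db\hat\alpha=\chi G^*\mu+K\mu,\\
K\mu=\chi_2\kappa+\psi\big[(1-\chi_2)\sB b+\chi_2\sB e+\db\chi_2\cdot\sP(b-e)\big]-\beta\,\db\psi .
\end{gathered}
\end{equation}
Note that $|y\,\db\chi_2|\le M(1-\chi_2)$ and $\chi_2|y|^M\le1-\chi_2$. So Lemma~\ref{lem:PB} and \eqref{eq:be} imply
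\begin{equation}\label{eq:Kbound}
|K\mu|\le C\|\mu\|_*\,\omega,\qquad\text{and therefore}\qquad\|\GG K\mu\|_\infty\le C\|\mu\|_* .
\end{equation}
None of the constants so far in this section depends on $y_0$.

Let $\MM$ be the real Banach space of symmetric $\mu\in L^\infty$ supported in $\Delta$. Define
\[
\Xi_g\colon\MM\to\MM\times\R^d,\qquad\Xi_g\mu=\big(\mu-\GG K\mu,\ (T\mu(g(c)))_{c\in\Cr_0}\big).
\]

\begin{lem}\label{lem:cont}
Let $g_j\to g$ in $C^{r(M)}$, and let $\mu_j\to\mu$ weak$^*$ in $\MM$. Then $G_j^*\mu_j\to G^*\mu$ weak$^*$ on $\Sigma$, $K_j\mu_j\to K\mu$ uniformly, and $\|\GG_j(K_j\mu_j-K\mu)\|_*\to0$. Moreover, $\Xi_g$ is a Fredholm operator of index $-d$.
\end{lem}

\begin{proof}
The first assertion follows by a change of variables off $\R$. We have $\alpha_j\to\alpha$ uniformly, and hence $\kappa_j\to\kappa$ uniformly. In the same way $e_j\to e$ and $b_j\to b$ weakly in $L^3$. So their images under $\sP$ and $\sB$ converge locally uniformly off $\R$. Combined with \eqref{eq:Kbound}, this gives
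\[
|K_j\mu_j-K\mu|\le\epsilon_j(1_Z+|y|^{3M/4}1_\Delta),\qquad\epsilon_j\to0 .
\]
Now apply \eqref{eq:Gomega} and Corollary~\ref{cor:green}. Taking $g_j=g$ and using \eqref{eq:Kbound} once more, we see that $(\GG K)^2$ is compact on $\MM$. So $1-\GG K$ is Fredholm of index $0$.
\end{proof}

\section{Absence of wandering discs}

In this section $g=f$. We call $\mu\in\MM$ \emph{stationary} if $\mu=\chi F^*\mu+K\mu$ and $T\mu(f(c))=0$ for all $c\in\Cr_0$.

\begin{lem}\label{lem:real}
If $\mu$ is stationary, then $\alpha=T\mu$ equals $\hat\alpha$ and vanishes on $\R$. In particular $\sB\mu=0$.
\end{lem}

\begin{proof}
By \eqref{eq:K}, $\alpha-\hat\alpha$ is entire and vanishes at $\infty$, so it is zero. Thus on $\R$ we have $\alpha=\chi_1\,\alpha\circ f/Df$, and $\alpha=0$ on $\Cr$. So $\alpha$ vanishes at all real points whose orbits leave $Y^+$ or hit $\Cr$. These points are dense, by Lemma~\ref{lem:sep}.
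\end{proof}

The next proof adapts Sullivan's idea \cite{Su} that a wandering disc would carry too many invariant Beltrami differentials.

\begin{prop}\label{prop:wander}
If $z_0,z_1,\dots$ is an $F$-orbit in $\{\chi>0\}\setminus\R$, then $\prod_j\lambda(z_j)=\infty$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:geom}(2), $\sum\theta(z_j)^2<\infty$. In particular $\sum y_j^2<\infty$, and the orbit accumulates only on $J(f)$. Fix a large number $H$, and let $B$ be the hyperbolic disc of radius $H$ about $z_k$. If $k$ is large, then Lemma~\ref{lem:geom}(3) shows inductively that $F^j$ maps $B$ diffeomorphically onto a set $B_j$ within hyperbolic distance $2H$ of $z_{k+j}$. Moreover,
\begin{equation}\label{eq:onB}
\prod_j\chi\circ F^j\to1\quad\text{and}\quad\GG^+\omega\to0\qquad\text{uniformly on $B$, as }k\to\infty .
\end{equation}

The sets $B_j$ and their mirror images are pairwise disjoint. Otherwise $|z_{j+p}-z_j|\to0$ for some $p\ge1$. The accumulation points of the orbit are then among the finitely many fixed points of $f^p$ in $J(f)$, and so $z_{jp}$ converges to one of them. This is impossible, since that point is repelling for $F^p$ and the orbit is not real.

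Let $p'$ be the codimension of the range of $\Xi_f$. Let $\mathcal S$ be the real span of the functions $\bar w^j1_{D(i,1/2)}$, $0\le j\le p'$, extended by symmetry. If $\sigma\in\mathcal S$ and $\sB\sigma=0$ on $D(i,1/2)$, then $\sigma$ annihilates $(w+i)^{-j}$ on that disc for all $j>m$. By Runge's theorem it annihilates all polynomials, so $\sigma=0$. Hence there is $\epsilon>0$ with
\begin{equation}\label{eq:Bsigma}
\sup_{D(i,1/2)}|\sB\sigma|\ge\epsilon\|\sigma\|_\infty\qquad(\sigma\in\mathcal S).
\end{equation}
Since $\sB$ commutes with increasing real affine maps, we may move $\mathcal S$ to the disc $D_k=D(z_k,|y_k|/2)\subset B$.

Given $\sigma\in\mathcal S$, push $\sigma|B$ forward to each $B_j$, and extend the result by symmetry and by zero. Call this differential $\sigma'$. The pointwise limit $\mu_\sigma=\lim_j(\chi F^*)^j\sigma'$ exists and is linear in $\sigma$. It satisfies $\mu_\sigma=\chi F^*\mu_\sigma$ and $\|\mu_\sigma\|_\infty\le\|\sigma\|_\infty$, and on $B$ it equals $\sigma\prod_j\chi\circ F^j$.

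As $\dim\mathcal S>p'$, there are $\sigma$ of norm $1$ and $\mu\in\MM$ with $\Xi_f\mu=(\mu_\sigma,0)$. By the open mapping theorem we may take $\|\mu\|_\infty\le C$, with $C$ independent of $H$ and $k$. This $\mu$ is stationary, so $\sB\mu=0$. On the other hand $\mu=\mu_\sigma+\GG K\mu$. By \eqref{eq:Kbound} and \eqref{eq:onB}, $\mu-\sigma\to0$ uniformly on $B$ as $k\to\infty$. The contribution of the complement of $B$ to $\sB\mu|D_k$ tends to zero as $H\to\infty$. This contradicts \eqref{eq:Bsigma}.
\end{proof}

\begin{lem}\label{lem:stat}
If $\mu$ is stationary, then $|K\mu|\le Cy_0\|\mu\|_\infty\,\omega$, with $C$ independent of $y_0$.
\end{lem}

\begin{proof}
Both $\alpha$ and $\tilde\alpha$ vanish on $\R$. So $\alpha=\sP\mu$, $\sP b=\tilde\alpha$ and $\sB b=0$. In particular $a=\rho|\alpha|$ is bounded, and $\alpha=\hat\alpha=\chi_2(\tilde\alpha-\psi\sP e)$. Put $a=0$ on $\R$, and read $\chi/\lambda$ as $0$ where $\chi=0$ or $F$ is real. By \eqref{eq:be} and Lemmas~\ref{lem:PB} and~\ref{lem:geom}(2),
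\[
a\le(\chi/\lambda)\,a\circ F+Cy_0(1-\chi/\lambda)\|\mu\|_\infty .
\]
By Proposition~\ref{prop:wander}, the products of $\chi/\lambda$ along every orbit tend to zero. Iterating the inequality, we get $a\le Cy_0\|\mu\|_\infty$. Hence on $\{|y|\le y_0\}$ we have
\[
|\kappa|\le Cy_0\|\mu\|_\infty,\qquad|\sP b|=|\tilde\alpha|\le Cy_0|y|\|\mu\|_\infty,\qquad|\sB e|+|\sP e|/|y|\le Cy_0|y|^M\|\mu\|_\infty .
\]
Also $\beta=\chi_2\sP e$ where $\db\psi\ne0$. Substituting these in \eqref{eq:K} proves the lemma.
\end{proof}

\section{Estimates for horizontal vector fields}\label{sec:hor}

\begin{defn}
Let $\HH_g(C)$ be the set of $v$ for which there is a function $\alpha\colon\R\to\R$, with modulus of continuity $Ct\log(2+1/t)$, such that
\begin{equation}\label{eq:hor}
v=\alpha\circ g-Dg\cdot\alpha\ \text{ on }Y\cap I,\qquad\alpha=0\ \text{ on }\Cr\cup\partial I .
\end{equation}
Let $\HH^M_g(C)$ be the set of $v\in X^{r(M)}$ for which \eqref{eq:hor} holds with $\alpha=T\mu$, where $\mu\in\MM$, $\|\mu\|_\infty\le C$ and
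\begin{equation}\label{eq:defect}
|\mu-G^*\mu|\le C|y|^M\qquad\text{for }x\in Y,\ |y|\le y_1 .
\end{equation}
Finally, let $E^M_g$ be the linear space $\bigcup_C\HH_g^M(C)$.
\end{defn}

These are the analogues of the horizontal vectors of \cite{Ly,ALM}. Both kinds of set are convex. For fixed $C$, membership is a closed condition on $(g,v)$, by Arzel\`a--Ascoli and by weak$^*$ compactness respectively. By \eqref{eq:loglip}, $\HH^M_g(C)\subset\HH_g(C'C)$ for an absolute constant $C'$.

\begin{thm}[Key estimate]\label{thm:key}
For each $g$ near $f$ there is a subspace of $X^{r(M)}$ of codimension at most $d$ whose elements satisfy $v\in\HH^M_g(C\|v\|_{r(M)})$.
\end{thm}

\begin{proof}
We claim that, for a suitable $y_0$ and all $g$ near $f$,
\begin{equation}\label{eq:apriori}
\|\mu\|_\infty\le C\|\Xi_g\mu\|\qquad(\mu\in\MM).
\end{equation}
Otherwise there are $g_j\to f$ and $\mu_j$ with $\|\mu_j\|_\infty=1$ and $\Xi_{g_j}\mu_j\to0$. We may assume that $\mu_j\to\mu$ weak$^*$. Since $\mu_j-\chi G_j^*\mu_j-K_j\mu_j\to0$, Lemma~\ref{lem:cont} shows that $\mu$ is stationary. It also shows that $\|\mu_j-\GG_jK\mu\|_*\to0$. By Lemma~\ref{lem:stat} and \eqref{eq:Gomega},
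\[
\|\mu\|_\infty\le\sup_j\|\GG_jK\mu\|_\infty\le Cy_0\|\mu\|_\infty ,
\]
where $C$ does not depend on $y_0$. We fix $y_0<1/C$. Then $\mu=0$, and so $\|\mu_j\|_*\to0$. Now \eqref{eq:Kbound} gives $\|\mu_j\|_\infty\to0$, a contradiction.

So $\Xi_g$ is injective, and its range has codimension $d$. For $v\in X^s$, with $\ell+2\le s\le r(M)$, the function
\[
\xi_v=-\chi_1\Big(v-\sum_{c\in\Cr_0}v(c)w_c\Big)\Big/Dg
\]
is $C^{s-\ell}$ on $\R$ and vanishes on $\Cr$. Extend it to $\C$ by its Taylor polynomial of order $s-\ell-1$, multiplied by $\psi$. Then
\begin{equation}\label{eq:xi}
|\db\xi_v|\le C\|v\|_s\,|y|^{s-\ell-1}1_\Delta .
\end{equation}
For $s=r(M)$ it follows from \eqref{eq:Gomega} that $\|\GG\db\xi_v\|_\infty\le C\|v\|_s$. On a subspace of codimension at most $d$ we can therefore solve
\[
\Xi_g\mu=\big(\GG\db\xi_v,\ (v(c))_{c\in\Cr_0}\big),
\]
and \eqref{eq:apriori} gives $\|\mu\|_\infty\le C\|v\|_s$. The solution satisfies $\mu=\chi G^*\mu+K\mu+\db\xi_v$, which implies \eqref{eq:defect}. It also implies $\alpha=\hat\alpha+\xi_v$. Since $\alpha(g(c))=v(c)$, this is the equation in \eqref{eq:hor}, and $\alpha=0$ on $\Cr$. Finally, $v(\pm1)=0$ and the periodic points in $\partial I$ are hyperbolic, so the equation forces $\alpha(\pm1)=0$.
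\end{proof}

\begin{cor}\label{cor:split}
Let $W\subset X^{r(M)}$ have dimension $d$, with $W\cap E^M_f=0$. Then for $g$ near $f$ and $v\in X^{r(M)}$ there is $w\in W$ with $\|w\|\le C\|v\|_{r(M)}$ and $v+w\in\HH^M_g(C\|v\|_{r(M)})$.
\end{cor}

\begin{proof}
Let $\|v\|_{r(M)}=1$. By the theorem there is $(t,w)\in\R\times W$ with $|t|+\|w\|=1$ and $tv+w\in\HH_g^M(C)$. If $t$ could tend to $0$ as $g\to f$, a limit of these vectors would be a non-zero element of $W\cap E^M_f$.
\end{proof}

To find such a space $W$ we need a cruder statement, in which the dimension is not controlled.

\begin{prop}\label{prop:weak}
There is a finite dimensional space $W_0\subset X^{r(M)}$ of polynomials with the following property. For $g$ near $f$ and $v\in X^{r(M)}$ there is $w\in W_0$ with $\|w\|\le C\|v\|_{r(M)}$ and $v+w\in\HH_g(C\|v\|_{r(M)})$.
\end{prop}

\begin{proof}
Let $s=M-1$ and $v\in X^s$. Put $\mu=\GG\db\xi_v$ and $\alpha=T\mu$. By \eqref{eq:xi} and Corollary~\ref{cor:green}, $\|\mu\|_*\le C\|v\|_s$. By \eqref{eq:K}, $\alpha=\hat\alpha+\xi_v-TK\mu$. Let $p\in C^\infty_c(\R)$ agree with $\alpha$ on $\Cr\cup\partial I$, and depend linearly on these values. On a neighbourhood of $Y\cap I$ in $I$ we have $(\alpha-p)\circ g-Dg\cdot(\alpha-p)=v+v'$, where
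\[
v'=\sum_{c\in\Cr_0}\big(\alpha(g(c))-v(c)\big)w_c+Dg\cdot(TK\mu+p)-p\circ g .
\]
Off $Z$ we have $|K\mu|\le C\|v\|_s|y|^M$. So $TK\mu$ is $C^M$ on a real neighbourhood of $Y$, with norm at most $C\|v\|_s$. Multiplying $v'$ by a cut-off function, we obtain $v'\in X^{s+1}$ with
\[
v+v'\in\HH_g(C\|v\|_s),\qquad\|v'\|_{s+1}\le C\|v\|_s .
\]
The inclusion $X^{s+1}\subset X^s$ is compact. So there is a finite dimensional space $W_0$ of polynomials, independent of $g$ and $v$, such that $v'=w_1-v_1$ with $w_1\in W_0$ and $\|v_1\|_s\le\frac12\|v\|_s$. Repeat the argument with $v_1$ in place of $v$, and sum the resulting series.
\end{proof}

\part*{Part B: Applications}

\section{Partial conjugacy classes}\label{sec:partial}

Let $\PP$ be the set of maps $g\in f+X^r$ near $f$ for which there is an increasing bijection $h_g\colon J(f)\cup\Pi\to J(g)\cup\Pi$ that fixes $\Pi$ pointwise and conjugates $f|J(f)$ to $g|J(g)$. We call $\PP$ the \emph{partial conjugacy class} of $f$. Membership depends only on $g|Y^+\cap I$. The critical values of $g\in\PP$ lie in $I$, so $g(I)\subset I$.

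We have $h_g\to\mathrm{id}$ uniformly as $g\to f$. Indeed, suppose that $x_j\to x$ and $h_{g_j}(x_j)\to x'$, where $x_j\in J(f)$. Then $x,x'\in J(f)$, and no point of $\Pi$ lies strictly between $f^k(x)$ and $f^k(x')$, for any $k$. So $x=x'$ by Lemma~\ref{lem:sep}.

\begin{rem}\label{rem:move}
Let $g\in\PP$ and $g'\in f+X^r$ be close to $f$. Let $h$ be a homeomorphism of $I$ which is close to the identity and fixes $\Cr$. If $g'\circ h=h\circ g$ on a fixed neighbourhood of $J(f)$, then $h(J(g))=J(g')$, because both sets lie near $J(f)$. Hence $g'\in\PP$.
\end{rem}

Next we record the critical relations in the basins. Order $\Cr\setminus\Cr_0$ so that the periodic points come first, and each non-periodic point comes after the other critical points on its orbit.
\begin{itemize}
\item If $c$ is periodic, let $c'=f^k(c)$ be the next critical point on its orbit. Put $R_c(g)=g^k(c)-c'$.
\item Otherwise let $k\ge1$ be the first time at which $f^k(c)$ is a point $f^j(c')$ on the orbit of an earlier critical point, or an attracting periodic point $p$. Put $R_c(g)=g^k(c)-g^j(c')$ or $R_c(g)=g^k(c)-p(g)$ accordingly, where $p(g)$ is the continuation of $p$.
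\end{itemize}
For exactly $\zeta(f)$ critical points there is no such time. We obtain a $C^{r-1}$ map $R$ with values in $\R^{\nu-d-\zeta(f)}$. A bump function with small support, constant near $c$, changes $R_c$ to first order and leaves the earlier components unchanged. So $DR(f)$ is onto, even on the smooth vectors supported off $Y^+$.

\begin{lem}\label{lem:basin}
In a $C^{\ell+3}$ neighbourhood of $f$, we have $\TT^r_f\cap(f+X^r)=\PP\cap R^{-1}(0)$.
\end{lem}

\begin{proof}
The attracting cycles of $f$ persist, and their basins cover $I\setminus J(g)$. If $g\in\TT^r_f$, then $g$ has no other attracting cycles. So the conjugacy sends each attracting periodic point to its continuation, and $g\in\PP\cap R^{-1}(0)$.

Conversely, let $g\in\PP\cap R^{-1}(0)$. Using fundamental domains, choose a conjugacy close to the identity on a small closed trapping neighbourhood $V$ of the attracting cycles. Since $R(g)=0$, it can be chosen to match the tails of the critical orbits. Extend it to a homeomorphism $k_0$ of $I$ which equals $h_g$ on $J(f)$ and sends $f^j(c)$ to $g^j(c)$ for all $c\in\Cr$ and $j\ge0$. Define increasing homeomorphisms $k_j$ by $g\circ k_{j+1}=k_j\circ f$. Then $k_{j+1}=k_j$ on the critical orbits and on $J(f)\cup f^{-j}(V)$. So $k_j$ converges pointwise to an increasing bijection of $I$, which is a conjugacy.

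Suppose that $p\in J(g)$ has period $j$ and multiplier $\pm1$. Then $p\notin\partial I$, and $p$ is topologically repelling on both sides. So $D^2g^{2j}(p)=0$ and $Sg^{2j}(p)=D^3g^{2j}(p)\ge0$. But Proposition~\ref{prop:schw}, summed along the orbit, gives $Sg^{2j}(p)<0$. Hence all periodic points of $g$ are hyperbolic.
\end{proof}

\section{Horizontal vector fields can be integrated}

We have two ways of moving inside $\PP$. The first gives smooth curves. It is related to the boundary regularity of asymptotically conformal maps \cite{AH,Dyn}.

\begin{prop}\label{prop:curve}
Let $k\ge2$ and $s\ge\ell+3$, and let $M>2(k+s)$ be admissible. Let $g\in\PP$ be close to $f$ in $C^{r(M)}$, and let $v_1,\dots,v_p\in\HH^M_g(C)$ satisfy $\|v_j\|_{r(M)}\le C$. Then there is a $C^k$ map $t\mapsto g_t\in\PP\cap(f+X^s)$, defined for small $t\in\R^p$, with
\[
g_t=g+\textstyle\sum t_jv_j+O(|t|^2).
\]
The size of its domain and its $C^k$ norm are uniform in $g$ and the $v_j$.
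\end{prop}

\begin{proof}
Let $\mu_j$ correspond to $v_j$, and put $\mu_t=\sum t_j\mu_j$ for small $t\in\C^p$. On the interior $D$ of $\{x\in Y,\ |y|\le y_1\}$ put
\[
\tilde\mu_t=\frac{\mu_G+G^*\mu_t}{1+\overline{\mu_G}\,G^*\mu_t},
\]
and put $\tilde\mu_t=\mu_t$ elsewhere. By \eqref{eq:defect}, $|\tilde\mu_t-\mu_t|\le C|y|^M$. Let $\mu_t^\delta$ equal $\mu_t$ for $|y|<\delta$, and $\tilde\mu_t$ elsewhere. These coefficients are holomorphic in $t$ and bounded by $1/4$. Let $H_t,\tilde H_t,H^\delta_t$ be the corresponding solutions of the Beltrami equation of the form $z+O(1/z)$, see \cite[Chapter 5]{AIM}. They are holomorphic in $t$ and symmetric for real $t$, and $\partial_{t_j}H_t|_{t=0}=T\mu_j$. They and their inverses are uniformly $\frac12$-H\"older on compact sets. Holomorphic dependence on the coefficient gives $|H_t^\delta-\tilde H_t|\le C\delta^M$.

The map $A_t=H_t\circ G\circ\tilde H_t^{-1}$ is holomorphic on $\tilde H_t(D)$, and $H_t^\delta\circ H_t^{-1}$ is holomorphic on $H_t(\{|y|<\delta\})$. Both are jointly holomorphic in $(t,z)$. Indeed, each is locally a uniform limit of interpolation polynomials whose nodes and values move holomorphically with $t$.

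Fix a compact neighbourhood $Y'\Subset Y$ of $J(f)$. By H\"older continuity, $A_t\circ H_t^\delta\circ H_t^{-1}$ is holomorphic on a complex $\delta^2/C$-neighbourhood of each real point $(t,x)$ with $t$ small and $x\in Y'$. There it differs from $H_t\circ G\circ H_t^{-1}$ by at most $C\delta^M$. Apply Cauchy's estimates to the successive differences for $\delta=2^{-j}$. It follows that $H_t\circ g\circ H_t^{-1}(x)$ has continuous and uniformly bounded derivatives in the real variables $(t,x)$, of all orders less than $M/2$. The same holds for $\tilde H_t\circ H_t^{-1}$. For $c_i\in\Cr_0$ the map $A_t$ has local degree $\ell_i$ at $\tilde H_t(c_i)$. So the first $\ell_i-1$ derivatives of $H_t\circ g\circ H_t^{-1}$ vanish at $H_t(c_i)$.

Let $P_t$ be the polynomial of degree at most $\nu+1$ for which $h_t=P_t\circ H_t$ fixes $\Cr\cup\partial I$. By \eqref{eq:hor}, $P_t=\mathrm{id}+O(|t|^2)$, and the derivative of $h_t\circ g\circ h_t^{-1}$ with respect to $t_j$ at $0$ is $v_j$. Take a cut-off function $\varphi$, supported in the interior of $Y'$ and equal to $1$ near $J(f)$. Put
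\[
g_t=\varphi\cdot h_t\circ g\circ h_t^{-1}+(1-\varphi)\big(g+\textstyle\sum t_jv_j\big).
\]
Then $g_t\in f+X^s$, and $g_t\in\PP$ by Remark~\ref{rem:move}.
\end{proof}

The second way gives curves which are only Lipschitz, but which can be prescribed modulo a finite dimensional space. Say that a finite dimensional space $W\subset X^r$ is \emph{sufficient} if, for some $C$, the set
\[
\Gamma(g,v)=\{w\in W:\ \|w\|\le C\|v\|_r,\ v+w\in\HH_g(C\|v\|_r)\}
\]
is non-empty for all $g$ near $f$ and all $v\in X^r$. These sets are compact and convex, and depend upper semicontinuously on $(g,v)$. For small $v$, let $\mathcal E(g,v)$ be the set of endpoints $w(1)$ of the Lipschitz solutions of
\[
\dot w(t)\in\Gamma(g+tv+w(t),\,v),\qquad w(0)=0 .
\]
We use the following standard properties of differential inclusions, see \cite[Chapters 1 and 2]{AC}.
\begin{enumerate}
\item[(D1)] $\mathcal E(g,v)$ is non-empty, compact and connected, and depends upper semicontinuously on $(g,v)$. Its elements have norm at most $C\|v\|_r$.
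\item[(D2)] Let $(g_p,v_p)$ depend continuously on $p$ in a compact finite dimensional ball. Then there are continuous maps $p\mapsto\sigma_j(p)\in W$, bounded by $C\sup\|v_p\|_r$, such that every limit point of $\sigma_j(p_j)$ with $p_j\to p$ lies in $\mathcal E(g_p,v_p)$. They are obtained from Lipschitz approximate selections of $\Gamma$.
\end{enumerate}

\begin{lem}\label{lem:flow}
If $W$ is sufficient, $g\in\PP$ is near $f$ and $v$ is small, then $g+v+\mathcal E(g,v)\subset\PP$.
\end{lem}

\begin{proof}
Let $g_t=g+tv+w(t)$. By measurable selection there are functions $\alpha_t$, measurable in $t$ and uniformly log-Lipschitz, which satisfy \eqref{eq:hor} for $g_t$ and $\dot g_t$. By Osgood's criterion they generate a unique flow $h_t$. It is close to the identity and fixes $\Cr\cup\partial I$. For $x\in I$ near $J(f)$, the function $z(t)=g_t(h_t(x))$ satisfies
\[
\dot z=\dot g_t(h_t(x))+Dg_t(h_t(x))\,\alpha_t(h_t(x))=\alpha_t(z).
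\]
So $g_t(h_t(x))=h_t(g(x))$, and Remark~\ref{rem:move} applies.
\end{proof}

\section{Partial conjugacy classes are Lipschitz graphs}\label{sec:graph}

Fix admissible exponents $M_0$ and $M_1>2(r(M_0)+2)$, and let $s_1=r(M_1)$.

\begin{thm}\label{thm:graph}
Let $f$ be $C^{s_1}$. There are a $d$-dimensional space $W\subset X^{s_1}$ of polynomials and a Lipschitz map $\Theta$, from a neighbourhood of $f$ in $f+X^{s_1}$ to $W$, such that near $f$
\[
\PP=\Theta^{-1}(0),\qquad\Theta(g+w)=\Theta(g)+w\quad(w\in W).
\]
Moreover, $\Theta(g+v)=\Theta(g)$ if $v$ is supported off $Y^+$.
\end{thm}

\begin{proof}
Adding to $f$ a small vector supported off $Y^+$ merely translates $\PP$. Each possible critical relation in the basins can be destroyed by bump functions, so a Baire generic vector of this kind leaves none. We may therefore assume that $\zeta(f)=\nu-d$. Then no multiplier of $f$ vanishes, and by Lemma~\ref{lem:basin}, $\PP$ agrees near $f$ with the conjugacy class $\TT_f$.

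\emph{Step 1: the analytic part of the class.} Let $\BB$ be the separable affine Banach space of maps in $f+X^{s_1}$ which extend holomorphically to $\Omega_1$ and continuously to its closure. It is dense in $f+X^{s_1}$. We claim that $\TT_f\cap\BB$ is a submanifold of $\BB$ of codimension $d$, possibly empty.

Let $g$ be one of its points. For small $a$, a neighbourhood of $g$ in $\BB$ lies in $\mathcal A_a^{\underline\nu}$. Conjugating $g$ by $\mathrm{id}+tp$, where $p$ is a polynomial vanishing on $\partial I$, shows that $p\circ g-Dg\cdot p$ is tangent to the manifold of Theorem~\ref{thm:CvS}. These vectors move the critical points independently. So, together with the polynomials in $X^{s_1}$, they span a dense subspace of $T_g\mathcal A_a^{\underline\nu}$. Hence the inclusion of $\BB$ is transversal to that manifold, and the claim follows.

\emph{Step 2: the choice of $W$.} Let $W_0$ be given by Proposition~\ref{prop:weak} for $M_0$. It is sufficient in $X^{r(M_0)}$. Write $W_0=W_1\oplus W_2$, where $W_1=W_0\cap E_f^{M_1}$. We claim that $\dim W_2\ge d$.

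Proposition~\ref{prop:curve} gives a continuous family $f_p=f+p+O(|p|^2)$ in $\PP\cap(f+X^{r(M_0)})$, for small $p\in W_1$. Fix a small $\delta>0$, and let $\|u\|_{r(M_0)}<\delta^2$. Apply (D2) to $f_p$ and $v_p=f+p+u-f_p=O(\delta^2)$, on the ball $|p|\le\delta$. The maps $\sigma_j$ are $O(\delta^2)$. By Brouwer's theorem there are $p_j$ with $p_j+\sigma_j(p_j)\in W_2$. Passing to a limit and using Lemma~\ref{lem:flow}, we see that $f+u+W_2$ meets $\PP$ near $f$.

Thus the image of the addition map $(\TT_f\cap\BB)\times W_2\to\BB$ has non-empty interior. This is a $C^1$ Fredholm map of index $\dim W_2-d$. If the index were negative, the image would be meagre by the Sard--Smale theorem \cite{Sm}. This proves the claim.

Choose $W\subset W_2$ of dimension $d$. By Corollary~\ref{cor:split} it is sufficient in $X^{s_1}$. From now on $\mathcal E$ refers to $W$.

\emph{Step 3: there is only one sheet.} Let $g\in\PP\cap\BB$ be near $f$, and let $v$ be tangent to $\BB$. By Lemma~\ref{lem:flow}, $\PP$ contains points $g+tv+w_t$ with $w_t\in W$ and $w_t=O(t)$. So $W$ and the tangent space of $\PP\cap\BB$ together span the tangent space of $\BB$. Since $\dim W=d$, the projection $\PP\cap\BB\to\BB/W$ is a local homeomorphism at all such points. In particular its fibres are discrete there.

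Let $\mathcal V$ be a small ball about $f$ in $f+X^{s_1}$. For $g\in\PP\cap\mathcal V$ and $h\in\BB\cap\mathcal V$, the set $h+\mathcal E(g,h-g)$ is connected and lies in a fibre of this projection. So it is a single point $\gamma(g,h)$. By (D1), $\gamma$ is continuous and
\begin{equation}\label{eq:gamma}
\|\gamma(g,h)-h\|\le C\|h-g\|_{s_1}.
\end{equation}
Fix $h_0\in\BB\cap\mathcal V$. By continuity and discreteness, $\gamma(g,h_0)=\gamma(f,h_0)$ for all $g\in\PP$ close enough to $f$. Both $\gamma(g,\cdot)$ and $\gamma(f,\cdot)$ are continuous lifts of the projection of the convex set $\BB\cap\mathcal V$ to $\BB/W$. So they coincide, and we write $\gamma(h)$ for their common value. By discreteness again, $\gamma(h)$ depends only on $h$ modulo $W$.

Now suppose that $g$ and $g'=g+v+w$ lie in $\PP$ close to $f$, where $w\in W$ and $g+v\in\mathcal V$. Choose $h_j\in\BB$ with $h_j\to g+v$ in $C^{s_1}$. By \eqref{eq:gamma} for $g'$, we have $\gamma(h_j)=\gamma(h_j+w)\to g'$. By \eqref{eq:gamma} for $g$, it follows that
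\begin{equation}\label{eq:cone}
\|w\|\le C\|v\|_{s_1}.
\end{equation}
For any $g$ near $f$, Lemma~\ref{lem:flow}, applied to $f$ and $g-f$, gives a small vector $\Theta(g)\in W$ with $g-\Theta(g)\in\PP$. By \eqref{eq:cone} it is unique, and it is a Lipschitz function of $g$. The remaining assertions follow from uniqueness.
\end{proof}

\section{Conjugacy classes are smooth manifolds}

\begin{prop}\label{prop:smooth}
There are $s_1\le s_2\le\cdots$, depending only on $\ell$, with the following property. If $f$ is $C^{s_k}$, then $\Theta$ is of class $C^{k-1,1}$ on a neighbourhood of $f$ in $f+X^{s_k}$.
\end{prop}

\begin{proof}
The case $k=1$ is Theorem~\ref{thm:graph}. Assume the statement for $k$. Take an admissible $M>2(k+2+s_k)$, and put $s_{k+1}=r(M)$. If $w\in W\cap E_f^M$, then Proposition~\ref{prop:curve} gives a curve $f+tw+O(t^2)$ in $\PP$. Applying $\Theta$ to it shows that $w=0$. So Corollary~\ref{cor:split} holds for this $M$.

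We claim that for $g$ near $f$ in $C^{s_{k+1}}$ and $\|v\|_{s_{k+1}}\le1$, the function $t\mapsto\Theta(g+tv)$ differs from a polynomial of degree at most $k$ by at most $C|t|^{k+1}$. Adding elements of $W$ to $g$ and $v$ changes this function by an affine one. So we may assume that $g\in\PP$ and $v\in\HH_g^M(C)$. Proposition~\ref{prop:curve} gives a curve $g_t=g+tv+t^2u_t$ in $\PP$, where $t\mapsto u_t\in X^{s_k}$ is bounded in $C^k$. As $\Theta(g_t)=0$, the claim for $k=1$ follows from the Lipschitz property. For $k\ge2$ we have
\[
\Theta(g+tv)=-t^2\int_0^1D\Theta(g+tv+\sigma t^2u_t)\,u_t\,d\sigma .
\]
The integrand is bounded in $C^{k-2,1}$ as a function of $t$, and the claim follows.

Consequently the $(k+1)$-st differences of $\Theta$ with a small step $v$ are $O(\|v\|_{s_{k+1}}^{k+1})$. This implies that $\Theta$ is $C^{k,1}$, by the usual converse of Taylor's theorem. Indeed, restrict $\Theta$ to a finite dimensional affine subspace and mollify. The $(k+1)$-st derivative is bounded on the diagonal, and so, by polarisation, it is bounded independently of the subspace. Interpolation along lines bounds the lower derivatives on a smaller ball. In the limit, the derivatives of $\Theta$ up to order $k$ exist and are Lipschitz.
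\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Since $f$ is an arbitrary point of its class, it suffices to work near $f$. By Lemma~\ref{lem:basin} and Proposition~\ref{prop:smooth}, the class meets $f+X^{s_{k+1}}$ in the zero set of the $C^k$ map $(\Theta,R)$. This map is a submersion. Indeed, $D\Theta$ is the identity on $W$, and it vanishes on the vectors supported off $Y^+$, where $DR$ is onto. Its target has dimension $d+(\nu-d-\zeta(f))=\nu-\zeta(f)$.

It remains to let the critical points move. For $g\in\CC_r$ near $f$, let $P_g$ be the polynomial of degree at most $\nu+1$ which fixes $\pm1$ and sends the critical points of $g$ to those of $f$. Put $r_k=s_{k+1}+k+\ell+1$. For $r\ge r_k$, the map $g\mapsto P_g\circ g\circ P_g^{-1}$ is $C^k$ from $\CC_r$ to $f+X^{s_{k+1}}$. It preserves conjugacy classes, and it is the inclusion on $f+X^r$. Its composition with $(\Theta,R)$ is the required submersion. This proves (1).

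For (2) we must check that the same map $\Theta$ is smooth at all $C^\infty$ points near $f$. Let $g\in\PP$ be such a point. As in Section~\ref{sec:graph}, we may assume that there are no relations in the basins, so that $\PP$ is also the partial conjugacy class of $g$. By Proposition~\ref{prop:smooth} for $g$, the set $\PP$ is near $g$ a $C^k$ submanifold of $f+X^{s_{k+1}}$ of codimension $d$. By \eqref{eq:cone} it is transversal to $W$. So $\Theta$ is $C^k$ near each point of $g+W$ in its domain, by the implicit function theorem.
\end{proof}

\section{Conjugacy classes are contractible}\label{sec:contr}

By Theorem~\ref{thmA}, $\TT_f^{r_1}$ is a $C^1$ submanifold of finite codimension of $C^{r_1}(I)$. So it is locally a graph with values in a finite dimensional space of polynomials. It follows that $\TT^r_f=\TT_f^{r_1}\cap C^r(I)$ is a metrizable manifold modelled on a Fr\'echet space. Such a manifold is contractible if every map of a sphere into it is null-homotopic \cite{Pa}. So let $g_s$, $s\in S^j$, $j\ge0$, be a continuous family in $\TT_f^r$.

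\subsection{Deforming a family to a family of polynomials}\label{sub:poly}
We approximate and then correct transversally, as in \cite[Theorem 9.2]{ALM} and \cite{CvS2}. By compactness there is a finite dimensional space $V$ of polynomials which is transversal to the class at every $g_s$. Fix an inner product on $V$, and let $V_s$ be the orthogonal complement of $V\cap T_{g_s}\TT^{r_1}_f$ in $V$. By the implicit function theorem, for each $u$ which is small in $C^{r_1}$ there is a unique small $w(s,u)\in V_s$ with $g_s+u+w(s,u)\in\TT_f^{r_1}$. The function $w$ is continuous.

Approximate $g_s$ by a continuous family $p_s$ of polynomials of bounded degree, and take $u=t(p_s-g_s)$, $0\le t\le1$. This gives a homotopy in $\TT_f^r$ from $g_s$ to a nearby family of polynomials of bounded degree. In particular, polynomials are dense in $\TT_f^r$.

By compactness the new family lies in $\mathcal A_a^{\underline\nu}$ for some $a>0$. If $f$ has no superattracting cycle, then Theorem~\ref{thm:CvS} contracts it within the class. This proves Theorem~\ref{thmB} in that case.

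\subsection{Superattracting cycles}
We reduce the general case to the previous one by a surgery in the basins. Let $O$ be the union of the orbits of the critical points which land on superattracting cycles. It is a finite set. Choose disjoint closed intervals $U_o$ about the points $o\in O$, and slightly smaller intervals $U'_o\Subset U_o$, with unions $U$ and $U'$. We require that $f(U_o)\Subset U'_{f(o)}$, that $U\setminus O$ contains no critical point, and that no critical orbit meets $\overline{U\setminus U'}$. If $U$ is small enough, we also have:
\begin{enumerate}
\item[$(*)$] Let a continuous map agree with $f$ on $O\cup(I\setminus U)$ and be strictly monotone on each component of $U\setminus O$. If all its orbits in $U$ converge to $O$, then it is conjugate to $f$ by an increasing homeomorphism fixing $\Cr$.
\end{enumerate}
To see this, first fix fundamental domains near the superattracting cycles which are crossed by all infinite critical orbits converging to these cycles. Take $U$ so small that it avoids these domains, their images up to the first return, and those orbits up to the crossing. Define the conjugacy to be the identity on the fundamental domains and outside the superattracting basins. Extend it forwards by the dynamics, and backwards as in Lemma~\ref{lem:basin}.

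Let $\hat f\in f+X^r$ be a small perturbation of $f$, supported in the interior of $U'$, with no periodic critical point. Let $E$ be the finite set consisting of $O$, $\partial U$, $\partial U'$, $f(\partial U)$, and the critical orbits which enter $U'$, up to their first entry. A \emph{marking} of a map $g$ in $\TT_f^r$ or $\TT^r_{\hat f}$ is the restriction to $E$ of a conjugacy $h$ from $f$ or $\hat f$ to $g$. It determines $h(U)$ and $h(U')$. A conjugacy can be prescribed freely on fundamental domains, apart from its values on the critical orbits. So the markings form a locally trivial bundle over the class, with contractible fibres.

Choose markings $h_s$ of $g_s$, and smooth diffeomorphisms $\phi_s$ of $I$ extending them, continuously in $s$. Let $\hat g_s$ equal $g_s$ off $h_s(U)$, and $\phi_s\circ\hat f\circ\phi_s^{-1}$ on $h_s(U')$. On the remaining intervals interpolate without critical points. This is possible because $f(\partial U)\subset E$. The pullback argument of Lemma~\ref{lem:basin} shows that $\hat g_s\in\TT^r_{\hat f}$, with marking $h_s$. By \S\ref{sub:poly}, the family $\hat g_s$ extends over the ball bounded by $S^j$, and then so do the markings.

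For $s$ in this ball, let $\mathcal F_s$ be the set of maps $g\in\CC_r$ which have the same critical points as $\hat g_s$ and satisfy
\[
g=\hat g_s\ \text{ off }h_s(U),\qquad g\circ h_s=h_s\circ f\ \text{ on }O,\qquad|Dg|<1\ \text{ on }h_s(U').
\]
These sets are non-empty and convex, and they admit local continuous sections. By $(*)$ they lie in $\TT_f^r$. A partition of unity gives a continuous section over the ball. By convexity, every section over $S^j$ is therefore null-homotopic in $\TT_f^r$.

Finally, for $s\in S^j$, replace $g_s$ on each interval $h_s(U_o)$ by
\[
g_s(h_s(o))+\kappa_s\cdot\big(g_s-g_s(h_s(o))\big).
\]
Here $\kappa_s$ is smooth, equals a small positive constant on $h_s(U'_o)$, equals $1$ near $\partial h_s(U_o)$, and is monotone in between. The result is a section of $\mathcal F_s$ over $S^j$. Deform $\kappa_s$ linearly to $1$. Throughout this deformation, orbits in $h_s(U)$ stay at least as close to $h_s(O)$ as they do under $g_s$. So by $(*)$ the deformation stays in $\TT_f^r$. Hence the family $g_s$ is null-homotopic, and Theorem~\ref{thmB} is proved. \qed

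\part*{Part C: Open questions}

The induction in Proposition~\ref{prop:smooth} makes $r_k$ grow exponentially with $k$. By contrast, quasisymmetric rigidity holds for $C^3$ maps \cite{CvS1}.

\begin{question}
For maps with quadratic critical points, is $\TT_f^r$ a connected $C^1$ manifold already for $r=3$ or $r=4$? Can $r_k$ be taken linear in $k$?
\end{question}

Part A does not use Theorem~\ref{thm:CvS}, but it does use that the critical orders are integers.

\begin{question}
Can the methods of Part A, together with quasisymmetric rigidity, replace Theorem~\ref{thm:CvS}? Do Theorems~\ref{thmA} and~\ref{thmB} hold for critical points of non-integer order?
\end{question}

\begin{thebibliography}{CdFvS}

\bibitem[AH]{AH} J.M. Anderson and A. Hinkkanen, \emph{Quasiconformal self-mappings with smooth boundary values}, Bull. London Math. Soc. \textbf{26} (1994), 549--556.

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

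\bibitem[AC]{AC} J.-P. Aubin and A. Cellina, \emph{Differential inclusions}, Springer, 1984.

\bibitem[ALM]{ALM} A. Avila, M. Lyubich and W. de Melo, \emph{Regular or stochastic dynamics in real analytic families of unimodal maps}, Invent. Math. \textbf{154} (2003), 451--550.

\bibitem[BS]{BS} V. Baladi and D. Smania, \emph{Smooth deformations of piecewise expanding unimodal maps}, arXiv:0710.1845.

\bibitem[C]{C} T. Clark, \emph{Regular or stochastic dynamics in families of higher degree unimodal maps}, Ergodic Theory Dynam. Systems \textbf{34} (2014).

\bibitem[CdFvS]{CdFvS} T. Clark, E. de Faria and S. van Strien, \emph{Dynamics of asymptotically holomorphic polynomial-like maps}, arXiv:1804.06122.

\bibitem[CvS1]{CvS1} T. Clark and S. van Strien, \emph{Quasisymmetric rigidity in one-dimensional dynamics}, arXiv:1805.09284.

\bibitem[CvS2]{CvS2} T. Clark and S. van Strien, \emph{Conjugacy classes of real analytic one-dimensional maps are analytic connected manifolds}, arXiv:2304.00883.

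\bibitem[CT]{CT} T. Clark and S. Trejo, \emph{The boundary of chaos for interval mappings}, arXiv:1903.06556.

\bibitem[Dyn]{Dyn} E. Dyn'kin, \emph{Estimates for asymptotically conformal mappings}, Ann. Acad. Sci. Fenn. Math. \textbf{22} (1997), 275--304.

\bibitem[dFdMP]{dFdMP} E. de Faria, W. de Melo and A. Pinto, \emph{Global hyperbolicity of renormalization for $C^r$ unimodal mappings}, Ann. of Math. \textbf{164} (2006), 731--824.

\bibitem[GSS]{GSS} J. Graczyk, D. Sands and G. \'Swi\c{a}tek, \emph{La d\'eriv\'ee schwarzienne en dynamique unimodale}, C. R. Acad. Sci. Paris S\'er. I \textbf{332} (2001), 329--332.

\bibitem[GSm]{GSm} C. Grotta-Ragazzo and D. Smania, \emph{Birkhoff sums as distributions II: Applications to deformations of dynamical systems}, arXiv:2104.04820.

\bibitem[Koz]{Koz} O. Kozlovski, \emph{Getting rid of the negative Schwarzian derivative condition}, Ann. of Math. \textbf{152} (2000), 743--762.

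\bibitem[LY]{LY} A. Lasota and J. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. \textbf{186} (1973), 481--488.

\bibitem[LSW]{LSW} M. Lin, W. Shen and Y. Wang, \emph{Complex analytic structure of hybrid classes of generalized polynomial-like mappings}, arXiv:2610.25983.

\bibitem[Ly]{Ly} M. Lyubich, \emph{Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture}, Ann. of Math. \textbf{149} (1999), 319--420.

\bibitem[dMvS]{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[Pa]{Pa} R. Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology \textbf{5} (1966), 1--16.

\bibitem[Se]{Se} R. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. \textbf{15} (1964), 625--626.

\bibitem[Sm]{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965), 861--866.

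\bibitem[vSV]{vSV} S. van Strien and E. Vargas, \emph{Real bounds, ergodicity and negative Schwarzian for multimodal maps}, J. Amer. Math. Soc. \textbf{17} (2004), 749--782. Erratum, ibid. \textbf{20} (2007), 267--268.

\bibitem[Su]{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I}, Ann. of Math. \textbf{122} (1985), 401--418.

\end{thebibliography}
\end{document}
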